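# The threshold for real hyperbolic disc bundles over surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gromov–Lawson–Thurston conjecture predicts that the hyperbolic disc bundles over a closed surface are those whose Euler number $e$ satisfies $|e/\chi|\leqslant1$. We show that, for convex cocompact structures, there is a threshold and that it is smaller than $1$. Namely, there is a constant $r_*\leqslant\frac34$ such that no circle bundle with $|e/\chi|>r_*$ is uniformized by a convex cocompact surface group, while, for each $r<r_*$, every circle bundle with $|e/\chi|\leqslant r$ over a surface of large genus is. In genus $2$ and $3$ we obtain the complete list.

## 1. Introduction

An oriented disc bundle over a closed oriented surface $\Sigma$ of genus $g\geqslant2$ is determined by $\chi:=2-2g$ and by its Euler number $e$. Gromov, Lawson, and Thurston [GLT] found hyperbolic structures on some nontrivial bundles and conjectured that $|e|\leqslant|\chi|$ is necessary for this. In [ACh], the conjecture is stated as a criterion.

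**1.1. GLT-conjecture.** The total space carries a complete real hyperbolic metric exactly when $|e|\leqslant|\chi|$.

**1.2. Known results.** Kapovich [Kap] bounded $|e|$ by a rapidly growing function of $g$. He also records an observation of Kuiper: $|e|\leqslant|\chi|$ holds if the zero section is homotopic to an embedded minimal surface. Similar inequalities for the normal bundle of an immersed minimal surface are in [FiP] and [LoM]. They do not bound $e$, because double points contribute to it. Indeed, Kuiper [Kui2] found hyperbolic manifolds homotopy equivalent to $\Sigma$ in which the self-intersection of $\Sigma$ exceeds $|\chi|$.

On the side of existence, Kuiper [Kui1] reached $|e/\chi|=\frac13$, and Luo [Luo] realized all $|e|\leqslant g-1$. Anan$'$in and Chiovetto [ACh] report the value $\frac35$. We do not rely on their examples: the faces there are paired by reflections, and formula (5.2) below gives $e=0$ for four mirror copies of one polyhedron.

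**1.3. Main result.** Call a pair $(e,g)$ *uniformizable* if some convex cocompact group $\Gamma\simeq\pi_1\Sigma$ of orientation-preserving isometries of $\mathbb H^4$, with domain of discontinuity $\Omega$, has $\Omega/\Gamma$ diffeomorphic to the circle bundle with Euler number $e$. This is the case whenever the open disc bundle carries a convex cocompact hyperbolic metric (Lemma 4.1).

We prove that there is a constant $r_*\in[\frac12,\frac34]$ with the following properties (Theorem 5.3).

* Every uniformizable pair satisfies $|e|\leqslant r_*|\chi|$ and $|e|<\frac34|\chi|$.
* For every $r<r_*$, all pairs with $|e|\leqslant r|\chi|$ and $g$ large enough are uniformizable.
* For $g=2,3$, a pair is uniformizable iff $|e|\leqslant g-1$.

So, for convex cocompact structures, the necessity in 1.1 is true and the sufficiency is false in every genus. The criterion becomes asymptotically correct for circle bundles once $1$ is replaced by $r_*$. We do not determine $r_*$, and we prove nothing about structures with cusps or geometrically infinite ones.

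The upper bound comes from minimal surfaces with boundary that have a prescribed normal Euler number. We find them by continuation, following Tomi and Tromba [ToT]. Keeping track of the normal Euler number, and using that branch points occur in codimension $2$, are ideas of Fine [Fin]; see also [BöT]. The new step is to let the group pass through representations that need not be discrete. Compactness is kept there by twisting a thin band many times, which Dirac's belt trick allows. The area estimate adapts Thurston's proof of the Milnor–Wood inequality (see [AMN]). The existence part uses necklaces of balls as in [GLT].

## 2. Continuation

In Sections 2 and 3, $S$ is a compact connected oriented surface with nonempty boundary, $\widetilde S$ is its universal cover, and $F:=\pi_1S$ has rank $m\geqslant3$.

A *contour* consists of a representation $\rho:F\to\operatorname{Isom}^+\mathbb H^4$ with no fixed point at infinity and an equivariant immersion $k:\partial\widetilde S\to\mathbb H^4$. It comes with a *wall*, an equivariant germ of a hypersurface containing $k$. It also comes with a *framing* $v$, an equivariant vector field along $k$ that is tangent to the wall and nowhere tangent to $k$.

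A *solution* is a complex structure on $S$ together with an equivariant, weakly conformal, harmonic map $u:\widetilde S\to\mathbb H^4$, smooth up to the boundary, with $u|_{\partial\widetilde S}=k\circ\theta$. Here $\theta$ is an equivariant diffeomorphism preserving each component of $\partial\widetilde S$ and its orientation. Solutions are taken up to isotopy of $S$.

A solution is *transverse* if it is nowhere tangent to the wall along the boundary. If it is also an immersion, then $v$ projects to a nowhere vanishing section of its normal bundle over $\partial S$. We denote the relative Euler number by $e(u,v)$. It is locally constant in families of transverse immersed solutions.

Let $A$, $K$, $K^\perp$ be the second fundamental form, the Gauss curvature, and the normal curvature of a solution. Let $\kappa$ be the total curvature of the contour over $\partial S$. The Gauss and Ricci equations and the Gauss–Bonnet formula give
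$$K=-1-\tfrac12|A|^2,\qquad|K^\perp|\leqslant\tfrac12|A|^2,\qquad\operatorname{Area}u+\tfrac12\int|A|^2\leqslant-2\pi\chi(S)+\kappa.\tag{2.1}$$

**2.2. Lemma.** *Let $u_i$ be solutions for a smoothly convergent sequence of contours. Measure a curve in $S$ by the length of its image under $u_i$. Suppose that, uniformly in $i$:*

(a) *the lengths of essential loops are bounded away from $0$;*

(b) *if a simple arc with ends on $\partial S$ is short, then the ends $a,b$ of its lift lie on one component of $\partial\widetilde S$, and $\theta_i(a)$ is close to $\theta_i(b)$;*

(c) *arcs of bounded length with ends on $\partial S$ fall into finitely many homotopy classes.*

*Then a subsequence converges smoothly, with its complex structures, to a weakly conformal harmonic map $u$. If the limiting wall is strictly convex and $u$ stays on its convex side near each boundary point, then $u$ is a transverse solution.*

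**Proof.** The energies are bounded by (2.1). Equip $S$ with the hyperbolic metric with geodesic boundary in the $i$-th conformal class. Suppose that these metrics had closed geodesics, or geodesic arcs orthogonal to the boundary, of length tending to $0$. The moduli of their collars would tend to infinity. The length–area inequality would then give short essential loops or short essential simple arcs, contrary to (a) and (b). By Mumford's theorem, the metrics subconverge after applying some diffeomorphisms $\varphi_i$.

The Courant–Lebesgue lemma and (b) make the boundary values equicontinuous. The maximum principle and the interior gradient estimate then make the maps equicontinuous. A conformal harmonic map that sends a boundary arc monotonically to a smooth arc is smooth up to the boundary, with estimates depending only on the geometry and on the modulus of continuity [HeH]. So all derivatives of the maps are bounded.

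In particular, a fixed filling system of arcs has bounded length. By (c), the $\varphi_i$ lie in finitely many isotopy classes. The maps cannot escape to infinity, since the limiting representation has no fixed point there. This proves the convergence.

For the last assertion, apply the Hopf lemma to the hyperbolic sine of the signed distance to the supporting hyperplane at a boundary point. It shows that the conormal derivative of $u$ is transverse to the wall. By conformality, the tangential derivative is nonzero too, so $\theta$ is a diffeomorphism. ∎

**2.3. Lemma.** *Any smooth path of contours $(\rho_s,k_s)$, $s\in[0,1]$, has arbitrarily small perturbations inside the walls, trivial at $s=0$, with the following property. The transverse solutions with $0<s<1$ are immersions, and they form a $1$-manifold.*

**Proof.** Fix a family of complex structures on $S$ parametrized by the Teichmüller space $\mathcal T$. Fix a separable Banach space of smooth perturbations $w$, dense among all admissible ones. Take $X\in\mathcal T$ and $\theta$ in a Sobolev class of high order. Let $u$ be the equivariant harmonic map with boundary values $k_s^w\circ\theta$. It is unique and depends smoothly on the data. We have to solve $q=0$, where $q:=\langle u_z,u_z\rangle dz^2$.

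Holomorphic quadratic differentials are parametrized by their imaginary parts along $\partial S$ together with their pairings with $T_X\mathcal T$. In these terms, the linearization of $q$ in $(X,\theta)$ at a solution is Fredholm of index $0$. Indeed, its principal part in $\theta$ is a Dirichlet-to-Neumann operator.

Let $u$ be a transverse solution with $s>0$. Let $z_1,\dots,z_r$ be its branch points, of orders $m_1,\dots,m_r$, and put $b:=\sum m_a\geqslant0$. Add the $z_a$ to the unknowns, and add the $8b$ real equations $\nabla_z^lu(z_a)=0$, $1\leqslant l\leqslant m_a$.

*We claim that the derivative of the enlarged system in all variables, $w$ included, has cokernel of dimension at most $4b$.*

Let $L$ be the linearization of $u\mapsto\nabla_{\bar z}u_z$, and put $\dot q(V):=2\langle\nabla_zV,u_z\rangle$. The image of the derivative contains the variation of the equations along every $V\in\ker L$. If $V$ is tangent to the wall along the boundary, we obtain it by varying $\theta$ and $w$. By transversality, the general case reduces to this one after subtracting an infinitesimal reparametrization $du(\eta)$. Such a reparametrization preserves the equations when combined with a motion of $X$ and of the $z_a$.

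By ellipticity and the Stokes formula, an element of the cokernel has the form
$$\ell(V)=\operatorname{Re}\int\mu\,\dot q(V)+c(V).$$
Here $\mu$ is a smooth Beltrami differential, which we may take to vanish near the $z_a$, and $c$ is a combination of the $\nabla^l_zV(z_a)$. We have just seen that $\ell$ vanishes on $\ker L$. Let $G$ solve $LG=\ell$ with zero boundary values. Then $\int\langle G,LV\rangle=\ell(V)$ for all smooth $V$, with no boundary condition on $V$. The field $G$ is smooth away from the $z_a$, and $G=O(|z-z_a|^{-m_a})$.

Put $\lambda:=\langle u_z,u_{\bar z}\rangle$, and let $\mathcal J$ be the suitably normalized Jacobi operator of the normal bundle. Away from the branch points,
$$2\langle LV,u_z\rangle=\partial_{\bar z}\dot q(V),\qquad(LV)^\perp=\mathcal JV^\perp+\lambda^{-1}\operatorname{Re}\big(\dot q(V)A_{\bar z\bar z}\big),\qquad\dot q\big(du(\eta)\big)=2\lambda\,\partial_z\bar\eta.$$
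Write $G=du(\zeta)+G^\perp$. For $V$ vanishing near the $z_a$, integration by parts gives
$$\operatorname{Re}\int\sigma\,\dot q(V)+\int\langle G^\perp,\mathcal JV^\perp\rangle=0,\qquad\sigma:=\lambda^{-1}\langle G^\perp,A_{\bar z\bar z}\rangle-\partial_{\bar z}\zeta-\mu.$$
Taking $V$ tangential, we see that $\lambda\sigma$ is antiholomorphic and vanishes on $\partial S$. So $\sigma=0$. Taking $V$ normal, we see that $G^\perp$ is a Jacobi field with zero Cauchy data. So $G^\perp=0$ by unique continuation.

Thus $\mu=-\partial_{\bar z}\zeta$, and $\zeta$ is meromorphic near $z_a$ with a pole of order at most $2m_a$. Suppose that all the principal parts vanish. Then $G$ is smooth, so $c=0$. Also $\mu$ annihilates all holomorphic quadratic differentials, because $\zeta|_{\partial S}=0$. Hence the cokernel injects into the space of principal parts, whose real dimension is $4b$. This proves the claim.

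For $b=0$, the derivative is onto. For $b>0$, discard at most $4b$ equations to make it onto. The nearby solutions with the same branching orders then lie in a Banach manifold whose projection to the space of perturbations is Fredholm of index at most $1+2r-4b<0$. Countably many such manifolds cover all the branched solutions. The Sard–Smale theorem completes the proof. ∎

## 3. Deformation

For a faithful convex cocompact $\rho$, denote by $\Omega_\rho$ its domain of discontinuity and put $Y_\rho:=\Omega_\rho/\rho(F)$.

We use the Epstein map [Eps] of a conformal metric $h$ on an open subset of $\mathbb S^3$. It sends $\xi$ to the point of $\mathbb H^4$ whose visual metric agrees with $h$ to first order at $\xi$. It is local and Möbius equivariant, and multiplying $h$ by a constant moves the image along its normals. As the constant tends to infinity, the principal curvatures tend to $1$. So a large multiple of any conformal metric on $Y_\rho$ yields the boundary of an invariant strictly convex set.

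Call a contour *convex* if $\rho$ is faithful and convex cocompact, $k$ is an embedding, and the wall is a strictly convex part of the boundary of an invariant convex set. Along a path of convex contours, conditions (a)–(c) hold. The maximum principle keeps the solutions in the convex sets. By Lemma 2.2, *the solutions along such a path are transverse and form a compact set.*

Through the Epstein map, any isotopy of framed links in a family $Y_{\rho_s}$ gives a path of convex contours, provided the links lift to equivariant embeddings of $\partial\widetilde S$. Two choices of the metric are joined by such a path: scale both up and interpolate.

Fix a spine of $S$ with one vertex and $m$ edges. The edges give a basis $g_1,\dots,g_m$ of $F$. A *ribbon* is an embedding $S\to Y_\rho$ that lifts to a $\rho$-equivariant embedding $\widetilde S\to\Omega_\rho$. It frames its own boundary, and it is determined up to isotopy by the framed spine. A sphere embedded in $Y_\rho$ is *dual* to an edge if it meets the spine exactly once, transversally, on that edge. The ribbon is *standard* if every edge has a dual sphere.

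*Adding an even number of full twists to an edge of a standard ribbon does not change its isotopy class.* Indeed, these twists are produced by rotating the spheres in a collar of the dual sphere, and $\pi_1\operatorname{SO}(3)=\mathbb Z/2$. This is the belt trick.

**Changing one generator.** Take a standard ribbon and an edge, with generator $g$. Let $F'$ be generated by the other $g_i$, and let $Y'$ be the conformal boundary for $\rho|_{F'}$. Let $\beta\subset S$ be the arc dual to the edge. Cut the spine at the midpoint of the edge. The cut spine lifts to an embedded graph in $Y'$. Its two ends have lifts $p^-$ and $p^+=\rho(g)p^-$ in $\mathbb S^3$.

After an isotopy, we can choose coordinates $x\in\mathbb R^3\cup\infty$ with the following properties. We have $p^+=0$. Near $0$, the ribbon lies in the plane $x_3=0$ and the edge lies on the $x_1$-axis. The cut spine arrives from $x_1<0$.

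Put $y:=x/|x|^2$ and let $\tau_s$ be the translation $y\mapsto y+(s,0,0)$. It fixes $p^+$ and preserves the axis and the plane. Define
$$\rho_s|_{F'}:=\rho|_{F'},\qquad\rho_s(g):=\tau_s\rho(g),\qquad0\leqslant s\leqslant T.$$
The translates of the cut spine under $\rho_s$ fit together into an equivariant immersed framed tree. We make no claim that $\rho_s$ is discrete for $0<s<T$.

For large $T$, the balls $\{y_1\geqslant T/2\}$ and $\rho(g)^{-1}\{y_1\leqslant-T/2\}$ are tiny. They embed disjointly in $Y'$ and touch the cut spine only at its ends. The map $\rho_T(g)$ sends the exterior of the second ball onto the interior of the first. By Klein's combination theorem, $\rho_T$ is faithful and convex cocompact, and $Y_{\rho_T}$ is obtained from $Y'$ by removing the two balls and gluing.

Our edge now has a *round* dual sphere. The dual spheres of the other edges lift from $Y_\rho$ to $Y'$ and miss the tiny balls, so they survive. Those that were round and disjoint remain so.

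Choose conformal metrics $h_s$ on $Y'$ for which $\rho_s(g)$ is an isometry near $p^-$. For $s=0,T$, we require $h_s$ to agree near the cut spine with a metric on $Y_{\rho_s}$. After scaling, the $h_s$ define convex sets $C_s$. Let $B_r$ be the ball of radius $r$ about the Epstein image of $p^+$. Scaling further, we achieve two more properties:

* $C_s$ and $\rho_s(g)C_s$ coincide in $B_{10}$;
* $B_{10}$ and $\rho_s(g)^{-1}B_{10}$ embed disjointly in $\mathbb H^4/\rho(F')$.

Thicken the tree to a thin ribbon, but give it width zero along a short segment $I\ni p^+$ whose Epstein image lies in $B_{1/2}$. We get *pinched* contours $k^0_s$ with framings $v^0$. Their two strands coincide along $I$.

Now reopen the band along $I$ to width $\varepsilon$, inserting $t$ full twists. For fixed $t$, the resulting contours $k_s^{t,\varepsilon}$ converge smoothly to $k_s^0$ as $\varepsilon\to0$. Their ribbon framings $v^t$ differ from $v^0$ by $t$ turns on each strand. Hence
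$$|e(u,v^t)-e(u,v^0)|=2t.\tag{3.1}$$

A *neck of size $r$* of a solution is a simple arc in $S$, isotopic to $\beta$, that has a lift whose image lies in $B_r$ and joins the two strands passing through $B_r$.

**3.2. Lemma.** *Consider contours in the walls of the $k^0_s$ that are sufficiently close to the $k^0_s$.*

(i) *Solutions with a neck of size $2$ are transverse. Along a path of contours whose two strands are disjoint, any sequence of such solutions subconverges to a transverse solution.*

(ii) *There is a constant $E$ with the following property. Let $u$ be an immersed solution with no neck of size $1$. If $u$ has a neck of size $2$, or if $s\in\{0,T\}$, then $|e(u,v^0)|\leqslant E$.*

**Proof.** In $\mathbb H^4/\rho(F')$, identify the closed balls $\overline B_3$ and $\rho_s(g)^{-1}\overline B_3$ by means of $\rho_s(g)$. The resulting space $N_s$ has fundamental group $F$. Its universal cover is a tree of copies of $\mathbb H^4$ glued along balls. The group $F$ acts on this cover properly, with translation lengths bounded below, uniformly in $s$. The contour $k_s^0$ defines a curve in $N_s$ that is embedded, except that it runs twice over $I$.

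Cut a solution along a neck of size $2$. The cut surface maps to $\mathbb H^4/\rho(F')$, and the two copies of the neck go to the identified balls. So the solution defines a map $S\to N_s$ that induces the identity of $F$ and assigns the same lengths to curves. This gives (a) and (c).

It also gives (b), with one exception: a short simple arc may join the two strands near $I$. Such an arc is a neck of size $1$. The exception does not occur along a path of contours with disjoint strands.

The distance to $C_s$ descends to $N_s$. Its pullback to $S$ is subharmonic and vanishes on $\partial S$, so it vanishes identically. Thus the solutions, and their limits, stay on the convex side of the wall near the boundary. Now (i) follows from Lemma 2.2.

Suppose that (ii) fails. Then there are solutions $u_i$ as in (ii), for contours converging to some $k^0_s$, with $|e(u_i,v^0)|\to\infty$. They have no neck of size $1$, so (b) holds. For $s\in\{0,T\}$, we argue in $\mathbb H^4/\rho_s(F)$ instead of $N_s$. By Lemma 2.2, the $u_i$ subconverge smoothly to a transverse solution, possibly branched in the interior.

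The number $2\pi e(u_i,v^0)$ is $\int K^\perp$ minus the boundary integral of the normal connection form. The first term is bounded by (2.1), and the second converges. This is a contradiction. ∎

**3.3. Proposition.** *Let $(\rho,k,v)$ be a convex contour that is joined by a path of convex contours to the framed boundary of a standard ribbon. Then there are contours arbitrarily close to it that have a transverse immersed solution with $e(u,v)=0$.*

**Proof.** We build a path of framed contours leading to a Fuchsian one.

Treat the edges one at a time. For a given edge, choose an even $t$ with $2t>E$, and then a small $\varepsilon$. By the belt trick, a path of convex contours leads to $k_0^{t,\varepsilon}$ with the framing $v^t$. Continue along $k_s^{t,\varepsilon}$, $0\leqslant s\leqslant T$, and call this part a *neck segment*. It ends at the boundary of a standard ribbon with one more round dual sphere. By (3.1) and Lemma 3.2(ii), the following holds on the neck segment and on its small perturbations.

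(∗) An immersed solution with $e(u,v^t)=0$ has a neck of size $1$, provided that it has a neck of size $2$ or that $s\in\{0,T\}$.

After $m$ steps, the edges have disjoint round dual spheres. Cut the spine at these spheres and lift it to $\mathbb S^3$. We get a framed star with $2m$ legs that end on $2m$ disjoint round balls. The generators pair the balls as in a classical Schottky group. After an isotopy, the legs end in circular arcs orthogonal to the spheres, and the ribbon lies in a round sphere near each tip.

Consider all configurations that consist of a framed embedded star with such tips and of Möbius maps $g_i$ continuing each leg into its partner, with the framing. They form a connected space. Indeed, oriented embedded discs in $\mathbb S^3$ are all isotopic, and each $g_i$ ranges over a coset of a connected group.

Along any compact path of configurations, compose the $g_i$ with the parabolic flows $\tau_s$ at the tips. After a long time, all the groups become classical Schottky groups containing the ribbon in their conformal boundary. For a group that is already of this kind, the flows only shrink the balls.

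So a path of convex contours leads to the following Fuchsian configuration. The group preserves a plane $\mathbb H^2$, and the ribbon is the quotient of a hemisphere bounded by $\partial\mathbb H^2$. Choose a conformal metric invariant under the rotations about $\mathbb H^2$. Then the contour bounds a convex region in $\mathbb H^2$, and its framing is a parallel normal field.

By the maximum principle, a solution for this contour lies in $\mathbb H^2$. It is therefore holomorphic of degree $1$ onto the region. So it is unique, and $e(u,v)=0$.

It is also nondegenerate. An infinitesimal deformation has zero normal part, because the Jacobi operator is $\Delta-2$. The deformation is then a reparametrization, so it is trivial.

Reparametrize the whole path by $[0,1]$, starting from the Fuchsian contour, and perturb it as in Lemma 2.3. Fix $s_1<1$ close to $1$. Let $\mathcal Z$ be the set of transverse solutions over $[0,s_1]$ with $e(u,v)=0$, where on the neck segments we also require a neck of size $2$.

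Having a neck of size $2$ is an open condition. By (∗), it holds automatically at the ends of the neck segments. So $\mathcal Z$ is open in the set of all transverse solutions.

The set $\mathcal Z$ is also compact. Any sequence in it subconverges to a transverse solution, by Lemma 2.2 or Lemma 3.2(i). The limit is immersed by Lemma 2.3, so it has $e(u,v)=0$. On a neck segment, the terms of the sequence have necks of size $1$ by (∗), so the limit has a neck of size $2$.

If there were no solution in $\mathcal Z$ over $s_1$, then $\mathcal Z$ would be a compact $1$-manifold with exactly one boundary point. This is impossible. ∎

## 4. Calculation

**4.1. Lemma.** *If a convex cocompact hyperbolic manifold $M$ is homeomorphic to the open disc bundle with Euler number $e$ over $\Sigma$, then $(e,g)$ is uniformizable.*

**Proof.** The end of $M$ has two product structures. So the conformal boundary is homotopy equivalent to the circle bundle. It is irreducible by the Poincaré conjecture. Since the circle bundle is Haken, the two are diffeomorphic by Waldhausen's theorem [Wal]. ∎

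From now on, $\Gamma$ uniformizes $(e,g)$, and we put $M:=\mathbb H^4/\Gamma$ and $Y:=\Omega/\Gamma$. The limit set $\Lambda$ is a circle, so $\Omega$ is connected and $\pi_1Y\to\Gamma$ is onto. This homomorphism kills the central fibre, and surface groups are Hopfian. Hence, for a hyperbolic metric on $\Sigma$, the fibration of $Y$ lifts to an equivariant circle fibration $p:\Omega\to\mathbb H^2$. By cocompactness, $p$ extends to a continuous map $\mathbb S^3\to\overline{\mathbb H}{}^2$ that sends $\Lambda$ homeomorphically onto $\partial\mathbb H^2$.

Take a nonseparating simple closed geodesic in $\Sigma$ and a section $c\subset Y$ over it. Let $v_0$ be the framing of $c$ by the fibre direction. In the infinite cyclic cover of $\Sigma$ dual to the geodesic, let $S_n$ be the union of $n$ consecutive fundamental domains. The subgroup $F_n:=\pi_1S_n$ of $\Gamma$ is convex cocompact. Its conformal boundary $Y_n$ contains the lifts $c_0,c_n$ of $c$ over $\partial S_n$.

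**4.2. Lemma.** *The manifold $Y_n$ is the union of $S_n\times\mathbb S^1$ and two solid tori whose meridians are the fibres. The ribbon $S_n\times\{1\}$ is standard. Its boundary is isotopic to $c_0\cup c_n$, with a framing that differs from $v_0$ by $\pm ne$ turns in total.*

**Proof.** The map $p$ presents $Y_n$ as a circle bundle over $S_n$ with two compactified funnels attached, the fibres over the ideal boundary being collapsed. The part over a funnel is homeomorphic, hence diffeomorphic, to a solid torus whose meridian is the fibre. So $Y_n\simeq\partial(S_n\times D^2)$. The spheres $\partial(\beta\times D^2)$, for the arcs $\beta$ dual to the edges, are dual spheres.

By the definition of the Euler number, the sections $\partial S_n\times\{1\}$ and $c_0\cup c_n$ differ by $\pm ne$ fibres in total. Both are isotopic to the cores of the solid tori. Under this isotopy, adding a fibre adds one turn to the framing. ∎

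Fix a $\Gamma$-invariant conformal metric on $\Omega$ whose Epstein hypersurface bounds the unit neighbourhood $C$ of a smooth strictly convex set $C'$. The image of $c_0\cup c_n$ in $\partial C$ is a convex contour for $F_n$.

A large multiple of the metric agrees near this link with a metric on $Y_n$ that defines a convex set. So Lemma 4.2 and Proposition 3.3 apply. After an arbitrarily small perturbation of the contour, we get a transverse immersed solution $u_n$ with
$$|e(u_n,v_0)|=n|e|.$$
We view $u_n$ as a map from $S_n$ to the infinite cyclic cover $\widehat M$ of $M$.

**4.3. Lemma.** *We have $n|e|\leqslant n|\chi|-\frac1{2\pi}\operatorname{Area}u_n+O(\sqrt n)$.*

**Proof.** Put $f:=\operatorname{dist}(\cdot,C')$, and let $U\subset S_n$ be the set where $f\circ u_n\geqslant\frac12$. The function $f^3$ is convex, and uniformly strictly so where $\frac12\leqslant f\leqslant2$. Integrating the Laplacian of $f^3\circ u_n$ gives $\operatorname{Area}U=O(1)$. By (2.1), $\int|A|^2=O(n)$. Hence $\int_U(1+|A|)=O(\sqrt n)$.

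Let $Z\to\widehat M$ be the sphere bundle of orthogonal complex structures compatible with the orientation. Let $\Theta$ be the curvature form of its vertical tangent bundle $\mathcal V$. On each fibre, $\Theta$ is the area form. The immersion $u_n$ has a Gauss lift $J:S_n\to Z$, and $J^*\mathcal V$ is the tensor product of the tangent and normal bundles. So
$$J^*\Theta=(K+K^\perp)\,dA=-dA-\omega,\qquad\omega:=\big(\tfrac12|A|^2-K^\perp\big)\,dA\geqslant0.$$
Here $-\omega$ is the pullback of the vertical part of $\Theta$.

Along the contour, let $J_0$ send the unit tangent to the inner normal of $C$. Extend $J_0$ to a small neighbourhood of the contour. Since $u_n$ lies in $C$, the boundary values of $J$ lie in the hemispheres centred at $J_0$.

Trivialize $\mathcal V$ over the complement of $-J_0$ by parallel transport along the meridians of the fibres, starting from the trivialization along $J_0$ given by the tangent and $v_0$. The connection form $\alpha$ satisfies $d\alpha=\Theta$. In polar coordinates on a fibre, $\alpha=(1-\cos\vartheta)\,d\varphi$.

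Multiply $\alpha$ by a nonincreasing function of $\vartheta$ that equals $1$ for $\vartheta\leqslant\frac{2\pi}3$ and vanishes near $\pi$. Multiply it also by a cutoff function supported near the contour. We obtain a form $\widetilde\alpha$ on $Z$, with bounds independent of $n$. On the fibres, $d\widetilde\alpha=\phi\,\Theta$ with $\phi\leqslant1$. By the Stokes formula,
$$2\pi\big(\chi(S_n)+e(u_n,v_0)\big)=\int J^*(\Theta-d\widetilde\alpha)\leqslant-\operatorname{Area}u_n-\int(1-\phi)\,\omega+O\Big(\int_U(1+|A|)\Big).$$
Thus $e(u_n,v_0)\leqslant n|\chi|-\frac1{2\pi}\operatorname{Area}u_n+O(\sqrt n)$. Reversing the orientation of $M$ gives the same bound for $-e(u_n,v_0)$. ∎

**4.4. Lemma.** *For some $L<2$, there is a closed $2$-form $\eta$ on $M$ such that $\big|\int_\Sigma\eta\big|=|\chi|$ and $|\eta(X_1,X_2)|\leqslant L^2/2\pi$ for all orthonormal $X_1,X_2$. There is also such a form with $L=\delta$, the Hausdorff dimension of $\Lambda$.*

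**Proof.** Let $\mu_x$, $x\in\mathbb H^4$, be a smooth equivariant family of probability measures on the circle $\partial\mathbb H^2$, with full support and no atoms. Put $t(x,\xi):=\mu_x[\xi_0,\xi]$ and $a:=d_xt$. The function $t$ identifies the fibres of the flat circle bundle over $M$ with $\mathbb R/\mathbb Z$, up to rotation. The form $dt-\int a\,d\mu_x$ is a connection on this bundle, and it does not depend on $\xi_0$.

Let $\eta$ be its curvature. Over $\Sigma$, the bundle is the unit tangent bundle, so $\big|\int_\Sigma\eta\big|=|\chi|$. Up to sign, $\eta(X_1,X_2)$ is twice the signed area enclosed by the closed plane curve $\xi\mapsto\big(a(X_1),a(X_2)\big)$. The length of this curve is the total variation of the vector measure $(\partial_{X_1}\mu,\partial_{X_2}\mu)$. If this variation is at most $L$, the isoperimetric inequality gives $|\eta(X_1,X_2)|\leqslant L^2/2\pi$.

Let $\nu_z$ be the visual measure of $z\in\mathbb H^2$, and let $\operatorname{vis}_x$ be that of $x\in\mathbb H^4$. The limit set has measure zero, so we can take
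$$\mu_x:=\int_\Omega\nu_{p(\xi)}\,d\operatorname{vis}_x(\xi).$$
Let $w_\xi$ be the unit vector at $x$ pointing to $\xi$, and let $w_\xi^\top$ be its projection to the span of $X_1,X_2$. The logarithmic gradient of $\operatorname{vis}_x$ is $3w_\xi$. The quantity $|w_\xi^\top|^2$ is uniformly distributed in $[0,1]$. Therefore the variation is at most
$$3\int|w^\top_\xi|\,d\operatorname{vis}_x=2.$$
The inequality is strict, since the $\nu_z$ have positive densities and $w_\xi^\top$ takes all directions. The variation is continuous and tends to $0$ as $x$ tends to $\Omega$. So its supremum $L$ is less than $2$.

For the second form, take the normalized Patterson–Sullivan measures [Sul] on $\Lambda\simeq\partial\mathbb H^2$. Their logarithmic gradient is $\delta(w_\xi-\overline w)$, where $\overline w$ is the mean of $w_\xi$. By the Cauchy–Schwarz inequality, the variation is at most $\delta$. ∎

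**4.5. Theorem.** *Every uniformizable pair satisfies*
$$|e|<\tfrac34|\chi|\qquad\text{and}\qquad|e|\leqslant(1-\delta^{-2})|\chi|.$$

**Proof.** The manifold $M$ is aspherical, and the boundary of $u_n$ projects close to one fixed curve, run once in each direction. So $\big|\int u_n^*\eta\big|=n|\chi|+O(1)$. By Lemma 4.4,
$$\operatorname{Area}u_n\geqslant2\pi n|\chi|/L^2-O(1).$$
Substitute this into Lemma 4.3, divide by $n$, and let $n\to\infty$. We get $|e|\leqslant(1-L^{-2})|\chi|$ for both values of $L$. ∎

## 5. Construction

A *piece* is a convex cocompact hyperbolic $4$-manifold, taken with its conformal boundary, together with a framed link in that boundary. We require the exterior of the link to be a product $S\times\mathbb S^1$ whose fibres are meridians, and $S$ to be a homotopy model of the manifold. Let $\lambda$ be the total difference between the given framing and the framing by a section.

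By Lemma 4.2, a group $\Gamma$ uniformizing $(e_\Gamma,g_\Gamma)$ gives pieces $X_\Gamma(n)$ with $\chi(S)=n\chi_\Gamma$ and $\lambda=ne_\Gamma$, for a suitable sign convention. *A neighbourhood of the framed link in $X_\Gamma(n)$ is conformally independent of $n$.*

**5.1. Proposition.** *Suppose that some uniformizable pair has $|e/\chi|=r>0$. Then there is a constant $c$ such that all pairs with $|e|\leqslant r|\chi|-c$ are uniformizable.*

**Proof.** Reversing the orientation if necessary, we can assume that $e_\Gamma>0$ for the given group $\Gamma$. It suffices to treat $e\geqslant0$. Let $\Gamma_1$ be Luo's group [Luo], with $g=2$ and $e=1$. Let $\Gamma_0$ be a Fuchsian group with $g=2$.

We can arrange that each link contains round segments. Given two pieces, remove from each the half-space over a small ball having such a segment as a diameter. Glue along the two totally geodesic faces, matching the framed links. The result is again a piece. The links undergo connected sum and the surfaces undergo boundary connected sum.

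Applying this twice, we form the sum $X(n,k,l)$ of $X_\Gamma(n)$, $X_{\Gamma_1}(k)$, and $X_{\Gamma_0}(l)$. A neighbourhood of its framed link is still independent of $n,k,l$.

Inside that neighbourhood, cover each component of the link by a necklace of an even number of small round balls. Consecutive balls should be orthogonal and the others disjoint. To do this, place the odd balls along the curve with centres about $2\sqrt2$ radii apart. Then take each even ball orthogonal to its two neighbours and centred near the curve.

Remove the half-spaces over these balls. What remains is a hyperbolic manifold with totally geodesic faces meeting at right angles. The faces, with their corners, do not depend on $n,k,l$. The ideal boundary is $S\times\mathbb S^1$, and the corners cut its boundary tori along fibres.

Take four such manifolds $P_1,\dots,P_4$, with possibly different parameters. Glue $P_1$ to $P_2$ and $P_3$ to $P_4$ along the odd faces. Glue $P_2$ to $P_3$ and $P_4$ to $P_1$ along the even faces. All the gluing maps are the identity.

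Four right angles meet at each corner. So we obtain a complete hyperbolic manifold with compact conformal boundary, that is, a convex cocompact one. It is oriented once we reverse the orientations of $P_2$ and $P_4$. It is homotopy equivalent to the closed surface glued from the four surfaces $S_j$, and its conformal boundary is a circle bundle over that surface.

The framing of the link gives a section of this bundle over the seams. The obstruction to extending it over $S_j$ is $\lambda_j$, counted with the orientation of $P_j$. If $N$ is the total number of balls in the necklaces, then
$$e=\lambda_1-\lambda_2+\lambda_3-\lambda_4,\qquad\chi=\sum_j\chi(S_j)-N.\tag{5.2}$$

Use $X(n+1,k+1,l+1)$ for $P_1$ and $X(1,1,1)$ for the other three. For some even constant $c_0$, we get
$$e=ne_\Gamma+k,\qquad|\chi|=c_0+n|\chi_\Gamma|+2k+2l,\qquad n,k,l\geqslant0.$$
Given $e\geqslant0$, take $n:=\lfloor e/e_\Gamma\rfloor$, so that $k<e_\Gamma$. Varying $l$, we realize every even $|\chi|\geqslant c_0+e/r+2e_\Gamma$. ∎

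Suppose that the three initial manifolds, with their conformal boundaries, are diffeomorphic to closed disc bundles, as the examples built from unknotted necklaces are. Then the manifolds just constructed are diffeomorphic to open disc bundles. Indeed, each $X_\Gamma(n)$ contains a product $S\times D^2$ that contains a neighbourhood of the link, and the rest of its interior is an open collar. The gluings take place along discs times arcs and can be made fibrewise.

**5.3. Theorem.** *Let $r_*$ be the supremum of $|e/\chi|$ over all uniformizable pairs.*

1. *We have $\frac12\leqslant r_*\leqslant\frac34$. No disc bundle with $|e|\geqslant\frac34|\chi|$ carries a convex cocompact hyperbolic structure. In particular, the tangent bundle of $\Sigma$ does not.*
2. *For every $r<r_*$, there is $g(r)$ such that all pairs with $g\geqslant g(r)$ and $|e|\leqslant r|\chi|$ are uniformizable.*
3. *For $g=2$ and $g=3$, the pair $(e,g)$ is uniformizable iff $|e|\leqslant g-1$.*

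**Proof.** The first assertion follows from Luo's example, Lemma 4.1, and Theorem 4.5. For the second, apply Proposition 5.1 to a uniformizable pair whose ratio exceeds $r$. For the third, Theorem 4.5 gives $|e|<\frac32$ if $g=2$ and $|e|<3$ if $g=3$. All pairs with $|e|\leqslant g-1$ are realized in [Luo]. ∎

## References

[ACh] S. Anan$'$in, P. V. Chiovetto, *A couple of real hyperbolic disc bundles over surfaces,* arXiv:1609.02206

[AMN] M. Adachi, Y. Matsuda, H. Nozawa, *Harmonic measures and rigidity for surface group actions on the circle,* arXiv:2207.08411

[BöT] R. Böhme, A. J. Tromba, *The index theorem for classical minimal surfaces,* Ann. of Math. **113** (1981), 447–499

[Eps] C. L. Epstein, *Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space,* preprint (1984); for arbitrary dimension, see also Section 2.3 of F. Vargas Pallete, Y. Wang, C. Wolfram, arXiv:2503.05690

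[Fin] J. Fine, *Knots, minimal surfaces and J-holomorphic curves,* arXiv:2112.07713

[FiP] J. Fine, D. Panov, *Symplectic Calabi–Yau manifolds, minimal surfaces and the hyperbolic geometry of the conifold,* J. Differential Geom. **82** (2009), 155–205

[GLT] M. Gromov, H. B. Lawson Jr., W. Thurston, *Hyperbolic 4-manifolds and conformally flat 3-manifolds,* Publ. Math. IHÉS **68** (1988), 27–45

[HeH] E. Heinz, S. Hildebrandt, *Some remarks on minimal surfaces in Riemannian manifolds,* Comm. Pure Appl. Math. **23** (1970), 371–377

[Kap] M. Kapovich, *Intersection pairing on hyperbolic 4-manifolds,* MSRI preprint (1992), arXiv:2510.16848

[Kui1] N. H. Kuiper, *Hyperbolic 4-manifolds and tessellations,* Publ. Math. IHÉS **68** (1988), 47–76

[Kui2] N. H. Kuiper, *Fairly symmetric hyperbolic manifolds,* in Geometry and Topology of Submanifolds II, World Scientific, 1990, 165–204

[LoM] J. Loftin, I. McIntosh, *The moduli spaces of equivariant minimal surfaces in $\mathbb{RH}^3$ and $\mathbb{RH}^4$ via Higgs bundles,* arXiv:1709.06013

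[Luo] F. Luo, *Constructing conformally flat structures on some Seifert fibred 3-manifolds,* Math. Ann. **294** (1992), 449–458

[Sul] D. Sullivan, *The density at infinity of a discrete group of hyperbolic motions,* Publ. Math. IHÉS **50** (1979), 171–202

[ToT] F. Tomi, A. J. Tromba, *Extreme curves bound embedded minimal surfaces of the type of the disc,* Math. Z. **158** (1978), 137–145

[Wal] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large,* Ann. of Math. **87** (1968), 56–88
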